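\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\VV}{\mathbb V}
\newcommand{\Oo}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title[The range of validity of Harris's conjecture]{The range of validity of Harris's conjecture on the Noether--Lefschetz locus}
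\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Baldi, Klingler and Ullmo proved that the exceptional components of the Noether--Lefschetz locus of surfaces of degree $d\ge5$ in $\PP^3$ are not Zariski dense. We show that only finitely many of them have codimension less than $\binom{d-1}3-\frac{97}{3528}d^3$, and that the constant $\frac{97}{3528}$ is optimal. For large $d$, they can accumulate only along subvarieties of codimension at least $d^3/18$. We also prove Harris's finiteness conjecture for $d\le18$. The proofs combine the Ax--Schanuel theorem with positivity results for foliations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Throughout, the ground field is $\C$ and $d\ge5$. Let $U_d$ be the space of smooth surfaces $X\subset\PP^3$ of degree $d$, and let $p_g=\binom{d-1}3$ be their geometric genus. The \emph{Noether--Lefschetz locus}
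\[
\NL_d=\{X\in U_d:\Pic(X)\ne\mathbb Z\cdot\Oo_X(1)\}
\]
has countably many irreducible components, which we regard as reduced subvarieties. By the explicit Noether--Lefschetz theorem of Green and Voisin, their codimensions lie between $d-3$ and $p_g$; see \cite{Gr,V89}.

\begin{defi}
A component of $\NL_d$ is \emph{exceptional} if its codimension is less than $p_g$.
\end{defi}

\subsection{Harris's conjecture and a question of Dan}
Harris conjectured that the exceptional components are finite in number. This holds for $d=5$ by Voisin \cite{V89}, and for $d=6$ by recent work of Adhihetty \cite{Ad}. For $d=6,7$, Voisin \cite{V90} proved it for the components whose natural scheme structure is reduced. She then disproved the conjecture for large $d$ divisible by $4$, and asked whether the exceptional components could be Zariski dense \cite{V91}.

\begin{thm}[Baldi--Klingler--Ullmo \cite{BKU}]\label{bku}
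The exceptional components of $\NL_d$ lie in a proper Zariski closed subset of $U_d$.
\end{thm}

This theorem gives no further bound on the closed subset, and does not say how much of the conjecture survives. The second point is raised in \cite{Dan}.

\begin{question}[Dan]
Up to which codimension does $\NL_d$ have only finitely many components?
\end{question}

Otwinowska \cite{Ot} describes the components whose codimension is linear in $d$. Our main result gives the optimal cubic bound. Put
\[
c_0=\frac1{2^3}+\frac1{3^3}+\frac1{7^3}+\frac1{42^3}=\frac{97}{588}=0.16496\ldots
\]

\begin{thm}\label{main}
\begin{enumerate}
\item For every $d\ge5$, only finitely many components of $\NL_d$ have codimension less than $p_g-c_0d^3/6$.
\item If $42$ divides $d$, infinitely many components have codimension less than $p_g-c_0d^3/6+2d^2$.
\end{enumerate}
\end{thm}

Asymptotically, then, Harris's conjecture holds in the first $491/588$ of the range of codimensions, and this fraction cannot be increased. The same proof makes Theorem \ref{bku} quantitative and settles the conjecture in low degree.

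\begin{thm}\label{closure}
Every irreducible component of the Zariski closure of the union of the exceptional components is either a component of $\NL_d$, or has codimension at least $p_g/2-c_0d^3/6$. This number exceeds $d^3/18$ for large $d$.
\end{thm}

\begin{thm}\label{low}
For $5\le d\le18$, the locus $\NL_d$ has only finitely many exceptional components.
\end{thm}

In particular, the loci of octics that Movasati \cite{Mo} proposes as a possible counterexample do not give infinitely many exceptional components.

\subsection{Remarks and questions}
In Section \ref{sec2} we show that infinitely many exceptional components force a large family of surfaces whose cohomology has a constant transcendental part. The idea of using the Ax--Schanuel theorem against atypical intersections is that of \cite{BKU0,BKU}; here we apply it to the cohomology of $X$ relative to a plane section. In Section \ref{sec3} we bound such families, using the work of Campana and P\u aun on foliations. The constant $c_0$ comes from the thresholds $\frac12,\frac56,\frac{41}{42}$, familiar from \cite{Ko94}. The examples of Section \ref{sec4} are a weighted version of Voisin's construction \cite{V91}.

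We do not determine the best constant for degrees not divisible by $42$, and we do not claim that Theorems \ref{closure} and \ref{low} are optimal.

\begin{question}
What is the smallest degree in which Harris's conjecture fails? Can $p_g/2$ be replaced by $p_g-O(d^2)$ in Theorem \ref{closure}?
\end{question}

\section{A consequence of Ax--Schanuel}\label{sec2}
Let $S=\bigoplus S_n=\C[x_0,\dots,x_3]$. From now on we replace $U_d$ by its preimage in $S_d$, which has dimension $p_g+2d^2+2$. For $F\in U_d$, let $X$ be the surface $F=0$, let $J$ be the Jacobian ideal, and let $R=S/J$. Let $\VV$ be the variation of Hodge structure with fibres $H^2(X,\Q)_{\rm prim}$, and write $\Fil$ for Hodge filtrations.

We use the results of Griffiths and Macaulay in \cite[Ch.~6]{Vbook}. The graded pieces of $\VV$ are $R_{d-4}$, $R_{2d-4}$ and $R_{3d-4}$. The cup product and the differential of the period map are given by multiplication, and the pairings $R_n\times R_{4d-8-n}\to R_{4d-8}\simeq\C$ are perfect. For $\lambda\in\Fil^1$ with image $\bar\lambda\in R_{2d-4}$, let $I_\lambda\subset S$ be the annihilator of $\bar\lambda$. Its pieces of degrees $d$ and $d-4$ are the two kernels of a pairing $S_d\times S_{d-4}\to\C$, so
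\begin{equation}\label{dual}
\dim I_{\lambda,d}=2d^2+2+\dim I_{\lambda,d-4}.
\end{equation}

\subsection{Plane sections}
Let $h=\ell_1\cdots\ell_m$ be a product of general linear forms, and let $C=X\cap\{h=0\}$. There is an exact sequence of mixed Hodge structures
\[
0\to H^1(C)\to H^2(X,C)\to H^2(X)_{\rm prim}\to0,
\]
and $H^2(X,C)$ is dual to $H^2(X\setminus C)$. Let $\mathrm{vol}$ generate $\Omega^3_{\PP^3}(4)$. For $q\in\{1,2\}$ and $P\in S_{qd-4+m}$, the class $\rho(P)=\Res_X(P\,\mathrm{vol}/hF^q)$ lies in $\Fil^{3-q}H^2(X\setminus C)$. It therefore annihilates $\Fil^qH^2(X,C)$. For $q=1$ these classes fill the annihilator.

Move $F$ in a direction $ht$, keeping $F\bmod h$ fixed. The derivative of $\rho(P)$ is the restriction of the class $-q\Res(tP\,\mathrm{vol}/F^{q+1})$ on $X$. Hence, if $\tilde\mu\in\Fil^qH^2(X,C)$ is transported flatly and has image $\bar\mu\in R_{(3-q)d-4}$, then up to a non-zero constant
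\begin{equation}\label{deriv}
\partial_{ht}\langle\tilde\mu,\rho(P)\rangle=tP\bar\mu\in R_{4d-8}.
\end{equation}

The next lemma is classical.

\begin{lem}\label{mono}
Fix $X$ and let $C$ vary among its smooth plane sections. The algebraic monodromy group $G$ of $H^2(X,C)$ is $\Hom(H^2(X)_{\rm prim},H^1(C))\rtimes\Sp(H^1(C))$.
\end{lem}

\begin{proof}
By Picard--Lefschetz theory $G$ surjects onto $\Sp(H^1(C))$. The kernel is thus $\Hom(H^2(X)_{\rm prim}/V_0,H^1(C))$ for some subspace $V_0$. By semisimplicity, $V_0$ lifts to $G$-invariant classes. In a Lefschetz pencil the local monodromies are $\tilde\mu\mapsto\tilde\mu\pm\langle\tilde\mu,\Delta_i\rangle\delta_i$, where the vanishing classes $\delta_i$ are non-zero and the thimbles $\Delta_i$ span $H_2(X,C)$. So every invariant class is zero, and $V_0=0$.
\end{proof}

\begin{lem}\label{divide}
Let $Z\subset U_d$ be irreducible and not contained in $\NL_d$, and let $H\subset\VV|_Z$ be a subvariation with finite monodromy. For general $F\in Z$ and general $\ell_1,\dots,\ell_m$, if $ht\in T_FZ$, then $t\in I_\lambda$ for all $\lambda\in\Fil^1H$, and $t\alpha\in J$ for all $\alpha\in H^{2,0}\subset S_{d-4}$.
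\end{lem}

\begin{proof}
After a finite cover, $H$ is constant. Take $(F,\ell_1,\dots,\ell_m)$ very general. Let $B$ be a smooth neighbourhood of $F$ in the subvariety of $Z$ where $F\bmod h$ is fixed, so that $ht\in T_FB$. On $B$, the preimage $\mathbb E$ of $H$ in $H^2(X,C)$ is an extension of constant variations. Its monodromy is a morphism of mixed Hodge structures
\[
H_1(B,\Q)\to H^\vee\otimes H^1(C),
\]
whose image has only the types $(-1,0)$, $(0,-1)$ and $(-1,-1)$.

Let $C_i$ be a component of $C$. By Lemma \ref{mono}, the Mumford--Tate group of $H\oplus H^1(C_i)$ contains $\Sp(H^1(C_i))$. So the image in $H^\vee\otimes H^1(C_i)$ is $H'\otimes H^1(C_i)$ for a sub-Hodge structure $H'\subset H^\vee$. The list of types forces $H'$ to consist of Hodge classes, and then $H'=0$ because $F\notin\NL_d$. The image thus lies in $H^\vee\otimes W_0H^1(C)$, where it vanishes for the same reason. By the theorem of the fixed part $\mathbb E$ is constant on $B$, and \eqref{deriv} gives the result.
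\end{proof}

For such a $Z$ we put, with $F$ and the $\ell_i$ general,
\[
\tau_m=\dim\,(T_FZ\cap\ell_1\cdots\ell_mS_{d-m}).
\]

\subsection{Families of Hodge loci}
Let $W\subset U_d$ be irreducible and not contained in $\NL_d$. After shrinking $W$ and passing to a finite \'etale cover, write $\VV|_W=\bigoplus\VV_i$, where the very general fibre of each $\VV_i$ is a simple Hodge structure. Let $\VV'\ne0$ be the sum of some of the $\VV_i$.

\begin{defi}\label{family}
A \emph{family of classes} is a smooth irreducible locally closed subvariety $\cE$ of the total space of $\Fil^1\VV'$, dominating $W$, on which the tautological class $\lambda$ has a non-zero component in each $\VV_i\subset\VV'$. We shrink $\cE$ so that $\cY=\ker(\nabla\lambda)\subset T_\cE$ has constant rank, and write this rank as $2d^2+2+e$. We call $e$ the \emph{excess}.
\end{defi}

Projection to $W$ identifies $\cY$ with a subspace of $I_{\lambda,d}$. We use the Ax--Schanuel theorem in the following form.

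\begin{thm}[Bakker--Tsimerman {\cite[\S1.2]{BT}}]\label{AS}
Let $\mathbb E$ be an admissible graded-polarizable variation of integral mixed Hodge structure on a smooth irreducible variety $B$, with connected algebraic monodromy group $N$. Let $\mathcal P\to B$ be the algebraic $N$-torsor of isomorphisms $\mathbb E_{b_0,\C}\to\mathbb E_{b,\C}$ generated by parallel transport. If an algebraic subvariety $\mathcal V\subset\mathcal P$ contains the flat lift of a Zariski dense irreducible analytic germ $\Lambda\subset B$, then $\dim\mathcal V\ge\dim\Lambda+\dim N$.
\end{thm}

Let $Z\subset W$ be a component of a very general fibre of the period map of $\VV'$. It is algebraic \cite{CDK}, it is not contained in $\NL_d$, and $\VV'|_Z$ has finite monodromy.

\begin{prop}\label{reduction}
If $\cE$ has excess $e>0$, then $Z$ satisfies
\[
\tau_1>d^2\qquad\text{and}\qquad\tau_2-\tau_3+\tau_4\ge\binom d2+e.
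\]
\end{prop}

\begin{proof}
For $(F,\lambda,\ell)$ in an open subset of $\cE\times S_1$, let $C=X\cap\{\ell=0\}$, a curve of genus $g=\binom{d-1}2$. Let $\mathbb E\subset H^2(X,C)$ be the preimage of $\VV'$. Let $r$ be the dimension of the image of $I_{\lambda,d-3}$ in $S/\ell S$ at a general point. By \eqref{dual} we have $I_{\lambda,d-4}\ne0$, so $r>0$.

Through a very general point, let $\Lambda^+$ be the germ of manifold on which $\ell$ and $F\bmod\ell$ are constant and $\lambda$ is flat. Its tangent space is $\cY\cap\ell S_{d-1}$. Lift the class $\lambda_0$ at the base point to $\tilde\lambda_0\in\Fil^1\mathbb E$. Its flat transport, taken modulo $\Fil^1$, defines a function
\[
\nu:\Lambda^+\to H^1(\Oo_C)=(S_{d-3}/\ell S_{d-4})^\vee.
\]
By \eqref{deriv}, $d\nu(\ell t)$ is the functional $P\mapsto tP\bar\lambda$. So $d\nu$ has constant rank, at most $g-r$. The germ $\Lambda=\nu^{-1}(0)$ is therefore smooth, and
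\begin{equation}\label{Lambda}
\dim\Lambda\ge2d^2+2+e-\binom{d+2}2-(g-r)=d^2+e+r.
\end{equation}

We claim that $\VV'$ has finite monodromy on the Zariski closure $B$ of $\Lambda$. We may shrink $B$, pass to a finite cover, and move the base point inside $\Lambda$. Let $N$ be the connected algebraic monodromy group of $\mathbb E|_B$. It acts trivially on $H^1(C)$. Since $\Lambda$ contains a Hodge generic point, $N$ is normal in the generic Mumford--Tate group of $\mathbb E$ on $\cE\times S_1$ \cite{An}. By Lemma \ref{mono}, the latter contains $\Hom(\VV',H^1(C))$.

Suppose that $N$ acts non-trivially on some $\VV_i\subset\VV'$. Its invariants in $\VV_i$ form a sub-Hodge structure, hence vanish. Taking commutators, we get
\begin{equation}\label{unip}
\Hom(\VV_i,H^1(C))\subset N.
\end{equation}
Consider
\[
\mathcal V=\{(b,\phi)\in\mathcal P:\ \phi(\lambda_0)=\lambda(b),\ \phi(\tilde\lambda_0)\in\Fil^1\}.
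\]
It contains the flat lift of $\Lambda$, so after shrinking it surjects onto $B$. Let $o$ be the dimension of the orbit $N\lambda_0$. By \eqref{unip}, the stabilizer of $\lambda_0$ acts transitively on the lifts of $\lambda_0$. Hence $\dim\mathcal V=\dim B+\dim N-o-g$, and Theorem \ref{AS} gives $\codim_B\Lambda\ge o+g$.

On the other hand, in a flat trivialization on $B$ the class $\lambda$ takes values in $N\lambda_0$. So $B\cap\Lambda^+$ is defined in $B$ by $o$ equations, and $\Lambda$ by at most $g-r$ further equations. This contradiction proves the claim.

The period map of $\VV'$ is thus constant on $\Lambda$, and \eqref{Lambda} gives $\tau_1\ge d^2+e+r$. Restriction to a plane gives $\tau_1-\tau_2\le\binom{d+1}2$. Lemma \ref{divide} with $m=3$ gives $r\ge\tau_3-\tau_4$. These three inequalities prove the proposition.
\end{proof}

\section{Proofs}\label{sec3}
The upper bounds of the introduction all follow from one statement.

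\begin{thm}\label{precise}
Every family of classes has excess $e\le c_0d^3/6$. If $d\le18$, or if $\VV'=\VV$, then $e\le0$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{main}(1), \ref{closure} and \ref{low}]
Let $(Y_n)$ be an infinite set of components of $\NL_d$. Let $W$ be an irreducible component of the Zariski closure of their union which is not one of the $Y_n$. The $Y_n$ contained in $W$ are dense in it, so $W\not\subset\NL_d$.

Over a small open subset of each of these $Y_n$, choose a non-zero flat rational Hodge class in $\VV$. Passing to a subset that is still dense, we may assume that these classes have non-zero components in the same $\VV_i$. Some component of the Zariski closure of their graphs dominates $W$ and gives a family of classes. The graphs it contains are dense and tangent to $\cY$. Hence $e\ge p_g-\codim Y_n$ for some $n$. Theorems \ref{main}(1) and \ref{low} follow.

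If the $Y_n$ are exceptional then $e>0$, so $\VV'\ne\VV$. Some $\VV_i$ therefore has $h^{2,0}\le p_g/2$. An open subset of the whole total space of $\Fil^1\VV_i$ is a family of classes for which $\cY$ has rank at least $\dim W-p_g/2$. Applying Theorem \ref{precise} to it gives Theorem \ref{closure}.
\end{proof}

The main step towards Theorem \ref{precise} is the following bound.

\begin{prop}\label{constant}
Let $Z\subset U_d$ be irreducible and not contained in $\NL_d$. Suppose that $\VV|_Z$ has a subvariation $H\ne0$ with finite monodromy. Then
\[
\tau_2-\tau_3\le\binom d2\qquad\text{and}\qquad\tau_4\le c_0d^3/6.
\]
If $d\le18$, then $\tau_2-\tau_3+\tau_4\le\binom d2$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{precise}]
Combine Propositions \ref{reduction} and \ref{constant}. If $\VV'=\VV$, then $\tau_1\le\dim J_d=16<d^2$ by infinitesimal Torelli.
\end{proof}

The rest of this section proves Proposition \ref{constant}.

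\subsection{A logarithmic form}
Choose $F_0\in Z$ and $\ell_1$ very general. Let $Z_1$ be the component through $F_0$ of the locus $F\equiv F_0\bmod\ell_1$ in $Z$. We freely shrink $Z_1$ and pass to finite \'etale covers, so that $Z_1$ is smooth and $H$ is constant. Fix $0\ne\alpha\in H^{2,0}$. Put $D=d-1$, and write
\[
F_z=F_0+\ell_1f_z,\qquad f_z\in S_D,\quad z\in Z_1.
\]
We view $F$ and $f$ as sections of $\Oo(d)$ and $\Oo(D)$ on $\PP^3\times Z_1$. Let $\mathcal X$ be the divisor of $F$, let $\mathcal U$ be its complement, and let $\Pi_\ell$ be the plane $\ell=0$.

Choose $x'\in\Pi_{\ell_1}$ with $F_0(x')\ne0$. The Leray spectral sequence gives
\[
H^3(\mathcal U,\{x'\}\times Z_1)=H^0(Z_1,\VV)(-1).
\]
By Deligne's theory, $\alpha$ thus defines a closed $3$-form $\omega$ on $\mathcal U$, logarithmic at infinity and restricting to zero on $\{x'\}\times Z_1$. Its residue $\eta$ along $\mathcal X$ restricts to $\alpha$ on each $X_z$. The class of $\eta$ has weight $2$, so $\eta$ is holomorphic on a smooth compactification of $\mathcal X$.

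\begin{lem}\label{kernel}
Let $z$ be general, and let $\ell$ be general or equal to $\ell_1$. If $\xi\in T_zZ_1$ and $\ell$ divides $t=\xi(F)$, then $\iota_\xi(F\omega)$ vanishes at all points of $\Pi_\ell\times\{z\}$.
\end{lem}

\begin{proof}
Put $\beta=F\omega$ and $\iota_\xi\beta=\gamma_0+\gamma_1+\gamma_2$, with
\[
\gamma_p\in H^0(\Omega^{2-p}_{\PP^3}(d))\otimes\textstyle\bigwedge^pT_z^\vee Z_1.
\]
Since $dF\wedge\beta=0$ along $\mathcal X$, we have along $X_z$
\begin{equation}\label{koszul}
t\beta=dF\wedge(\gamma_0+\gamma_1+\gamma_2).
\end{equation}
Let $d_xF$ be the part of $dF$ along $\PP^3$, and let $C=X_z\cap\Pi_\ell$.

The first component of \eqref{koszul} reads $t\alpha\,\mathrm{vol}=d_xF\wedge\gamma_0$. It determines $\gamma_0$, because $H^0(\Omega^2_{\PP^3}(\log X_z))=0$. By Lemma \ref{divide} we have $(t/\ell)\alpha\in J$, so the equation is also solvable with $t/\ell$ in place of $t$. Hence $\ell$ divides $\gamma_0$.

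The second component now gives $d_xF\wedge\gamma_1=0$ on $C$. So $\gamma_1|_C=c\,d_xF$ for a constant $c\in T_z^\vee Z_1$. The residue theorem for $\gamma_1/F$ on $\Pi_\ell$ gives $c=0$. Then $\gamma_1/F$ has coefficients in $H^0(\Omega^1_{\PP^3}|_{\Pi_\ell})=0$.

The third component gives $\gamma_2|_C=0$, so $\gamma_2/F$ is constant on $\Pi_\ell$. For $\ell=\ell_1$, a case which applies to every $\xi$, this constant is zero by evaluation at $x'$. For general $\ell$ it is zero by evaluation on $\Pi_\ell\cap\Pi_{\ell_1}$.
\end{proof}

\subsection{A quotient of the family}
A \emph{quotient} is a dominant rational map $\sigma:\PP^3\times Z_1\dashrightarrow M$ over $\PP^3$, with irreducible general fibre and with $M$ smooth and projective. After blowing up $M$, we assume that $\sigma$ sends no divisor into codimension at least $2$.

The \emph{test curves} are the curves $\sigma_z(L)$, for general $z$ and a general line $L$. They cover $M$ and avoid any given subset of codimension $2$, so further blow-ups change nothing near them. Degrees and slopes are computed on test curves, and \emph{regular} means regular near the test curves. Put $\cT=T_{M/\PP^3}$, and write
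\[
\cT|_{\sigma_z(L)}=\bigoplus\Oo(k_i),\qquad k_1\ge k_2\ge\cdots.
\]
Since $\sigma$ is dominant, all $k_i\ge0$. We extend the sequence by zeros. If $f$ descends to $M$, we put $\cK=\ker(df:\cT\to\Oo(D))$. The zero divisor of $F$ near the test curves is then the image $V$ of $\mathcal X$, with multiplicity one.

We use three positivity theorems.
\begin{itemize}
\item[(P1)] A foliation whose minimal slope is positive for a movable curve class has algebraic, rationally connected leaves \cite[Thm.~1.1]{CP19}. Minimal slopes add under tensor products \cite[\S2]{CP19}.
\item[(P2)] Let $\cF$ be the foliation defined by a fibration of a projective manifold, with general fibre $N$. Let $\Delta$ be a $\Q$-divisor with simple normal crossings and coefficients in $[0,1]$. If $K_N+\Delta|_N$ is pseudo-effective, so is $\Delta-c_1(\cF)$; see \cite[Thm.~2.11]{CP15} and \cite[proof of Thm.~3.4]{CP19}.
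\item[(P3)] For a semistable family of normal crossings pairs over a projective curve, the direct image of the sheaf of relative logarithmic $p$-forms is nef \cite[Thm.~3]{FFS}.
\end{itemize}

\begin{prop}\label{quotient}
After replacing $Z_1$ by $Z_1\times\mathbb G_m^s$ for some $s$, there is a quotient to which $f$ and $\omega$ descend, with the following properties.
\begin{itemize}
\item[(a)] $\cK$ has no subsheaf of positive degree. In particular $\sum k_i\le D$.
\item[(b)] If $k_j-k_{j+1}\ge2$, there is a foliation $\cF_j\subset\cT$ restricting to $\bigoplus_{i\le j}\Oo(k_i)$ on test curves.
\item[(c)] Every line bundle is isomorphic to some $\Oo(n)$ near the test curves.
\item[(d)] There is a subspace $T^\circ\subset T_zZ_1$ of dimension $\tau_2$ which injects into the sections of $\sigma_z^*\cT$ vanishing on $\Pi_{\ell_2}$. The elements that also vanish on $\Pi_{\ell_3}$, respectively on $\Pi_{\ell_3}\cup\Pi_{\ell_4}$, form a subspace of dimension $\tau_3$, respectively $\tau_4$.
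\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: contracting along planes.} Let $Z_{z,\ell}$ be the component through $z$ of the locus where $F\bmod\ell$ is fixed. Consider the subvarieties $\{x\}\times Z_{z,\ell}$, for $(x,\ell,z)$ general with $x\in\Pi_\ell$. Call a quotient \emph{admissible} if it contracts these subvarieties, if $f$ and $\omega$ descend to it, and if it satisfies:
\begin{itemize}
\item[$(*)$] whenever the splitting type of a vector bundle on test curves has a gap of at least $2$, the summands above the gap are the restriction of a subsheaf.
\end{itemize}
The quotient by chains of these subvarieties \cite[\S IV.4]{Ko96} is admissible. Indeed $f$ is constant on them. They are tangent to the kernel of the closed form $\omega$ by Lemma \ref{kernel}, so $\omega$ descends. For $(*)$, the Grauert--M\"ulich theorem \cite[II.2.1.4]{OSS}, whose proof applies to reflexive sheaves, provides the subsheaf on each $\PP^3\times\{z\}$. Its fibre at $x$ is determined by the curve $\sigma_z(L)$ for a general line $L$ with $x\in L\subset\Pi_\ell$. That curve is constant along $Z_{z,\ell}$, so the subsheaf descends.

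\emph{Step 2: an admissible quotient $M$ of minimal dimension satisfies} (a). Otherwise, let $\cK^+\ne0$ be the part of the Harder--Narasimhan filtration of $\cK$ with positive slopes. The bracket $\bigwedge^2\cK^+\to\cK/\cK^+$ vanishes for slope reasons. By (P1), $\cK^+$ defines a fibration $\pi:M\to M'$, which we may take to be a morphism. We show that $M'$ is admissible.

Clearly $f$ descends. Let $\mathcal G$ be a bundle on $M'$, and let $\mathcal G_1\subset\pi^*\mathcal G$ be given by $(*)$. Differentiation along the fibres gives a linear map $\cK^+\to\mathcal Hom(\mathcal G_1,\pi^*\mathcal G/\mathcal G_1)$. Its target is negative on test curves, so it vanishes and $\mathcal G_1$ descends.

The form $\omega$ on $M$ is logarithmic, because its pull-back is. Its poles lie in a normal crossings divisor $V+\Delta$, where $\Delta$ misses the test curves. The divisor $V$ misses the general fibre $N$ of $\pi$. It suffices to prove
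\begin{equation}\label{nolog}
H^0(N,\Omega_N^p(\log\Delta))=0\qquad\text{for all }p>0.
\end{equation}
Indeed, filtering by the number of vertical differentials then shows that $\cK^+$ lies in the kernel of $\omega$, and $\omega$ is closed.

If \eqref{nolog} fails, these forms generically span a saturated subsheaf $0\ne\mathcal Q\subset\bigwedge^p(\cK^+)^\vee$, and $\deg\mathcal Q<0$. Pull back $\pi$ to a test curve $\Gamma$ and normalize. The foliation $\cK^+$ is regular along $\Gamma$ and transverse to it. So the resulting family is smooth along its tautological section, with relative tangent bundle $\cK^+|_\Gamma$ there, and this section avoids $\Delta$.

Perform semistable reduction after a finite cover $\Gamma'\to\Gamma$. Logarithmic forms stay logarithmic on every model, so the relative logarithmic forms are regular along the section of our smooth model. Evaluation along the section maps the nef bundle of (P3) generically onto $\mathcal Q|_{\Gamma'}$. Thus $\deg\mathcal Q\ge0$, a contradiction. So $M'$ is admissible, contrary to minimality.

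\emph{Step 3: a torus bundle.} Let $E_1,\dots,E_s$ generate the N\'eron--Severi group of $M$. Let $\widehat M\to M$ be the $\mathbb G_m^s$-bundle of the line bundles $\Oo(E_i)\otimes\Oo(-\deg E_i)$. Their pull-backs by $\sigma_z$ are trivial, so $\sigma$ lifts to a quotient of $\PP^3\times Z_1\times\mathbb G_m^s$, with target a compactification of $\widehat M$. We check (a)--(d) for it.

Classes in $\Pic^0(M)$ come from the Albanese variety, in which test curves are contracted. They are thus represented by divisors that miss the test curves. This gives (c).

The new $\cT$ is pulled back from an extension of the old $\cT$ by $\Oo^s$, and likewise for $\cK$. Harder--Narasimhan filtrations are invariant under the torus, so (a) persists. Property $(*)$ gives the subsheaves in (b), and the bracket $\bigwedge^2\cF_j\to\cT/\cF_j$ vanishes for degree reasons.

Finally, let $\xi$ be a tangent vector to the old $Z_1$ such that $\ell_2$ divides $\xi(F)$. A lift of $\xi$ gives a section whose restriction to $\Pi_{\ell_2}$ lies in $\Oo^s$, hence is constant. So a unique lift vanishes on $\Pi_{\ell_2}$. If a further general $\ell$ divides $\xi(F)$, this lift is constant on $\Pi_\ell$, hence zero there. The converse, and injectivity, follow by applying $df$. This proves (d).
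\end{proof}

\subsection{Restrictions on the splitting type}
Fix $M$ as in Proposition \ref{quotient}. The residue $\eta$ descends to a holomorphic form on a smooth projective model of $V$.

\begin{lem}\label{rc}
Let $M\dashrightarrow B$ be a rational fibration over $\PP^3$ such that $V$ dominates $B$. The general fibre of $V\dashrightarrow B$ is neither a point nor an irreducible rational variety.
\end{lem}

\begin{proof}
Otherwise $\eta$ comes from a holomorphic form on a smooth projective model of $B$. The map $X_z\dashrightarrow B$ extends to $\PP^3\dashrightarrow B$, so $\alpha=0$.
\end{proof}

\begin{lem}\label{threshold}
Let $\cF\subset\cT$ define a fibration of some quotient to which $f$ descends. Suppose that its general fibre $N$ is rational, that $f|_N$ is non-constant, and let $\Phi$ be a general level set of $f|_N$.
\begin{enumerate}
\item If $\dim N=1$ and $\deg\cF>D/2$, then $\Phi$ is a single point.
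\item If $\dim N=2$ and $\deg\cF>5D/6$, then all components of $\Phi$ are rational.
\end{enumerate}
\end{lem}

\begin{proof}
Resolve $f$, and let $\Delta$ be its reduced polar divisor, which we take to have normal crossings. It has degree $0$. For general $s\in S_D$, the divisor $f=s$ has degree $D$ and cuts out $\Phi$. By (P2), if $K_N+\Delta+\theta\Phi$ is pseudo-effective for a rational $\theta\in[0,1]$, then $\deg\cF\le\theta D$. Taking $\theta=1/2$ gives (1).

For (2), suppose that $\Phi$ has a component of positive genus. Then $K_N+\Phi$ is effective. As $\Phi$ is linearly equivalent to a divisor supported on $\Delta$, the class $K_N+\Delta+\theta\Phi$ is pseudo-effective for some $\theta<1$. It is not so for $\theta=5/6$. The minimal model program for $(N,\Delta+\frac56\Phi)$ therefore ends with a Mori fibre space. On its general fibre, $\Phi$ and $\Delta$ are ample and $K+\Delta+\theta\Phi\equiv0$ for some $\theta\in(5/6,1)$.

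If this fibre is a curve, then $a+b\theta=2$ with integers $a,b\ge1$, which is impossible. If it is a surface, adjunction to a component of $\Delta$, of genus $g$, gives
\[
2g-2+\sum_i\Bigl(1-\frac1{m_i}+\frac{\theta n_i}{m_i}\Bigr)=0,
\]
with $m_i\in\{1,2,\dots,\infty\}$ and integers $n_i\ge0$, where $n_i=0$ if $m_i=\infty$. Log canonicity at $5/6$ gives $n_i\le1$. Let $n\ge1$ be the number of $i$ with $n_i=1$. Then
\[
\delta:=2g-2+n+\sum_{n_i=0}\Bigl(1-\frac1{m_i}\Bigr)=(1-\theta)\sum_{n_i=1}\frac1{m_i},
\]
so $0<\delta<n/6$. If $g\ge1$, then $\delta\ge n$. If $g=0$, a positive $\delta$ is at least $1/6$, $1/2$ or $n-2$ according as $n=1$, $n=2$ or $n\ge3$. Each case is a contradiction.
\end{proof}

Suppose $k_2-k_3\ge2$. Let $T'\subset T_zZ_1$ be the space of vectors whose associated sections lie in $\sigma_z^*\cF_2$. We call $\cF_2$ \emph{generated} if these sections span it at a general point.

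\begin{lem}\label{second}
Suppose that $k_2-k_3\ge2$, that $k_1+k_2>D/2$, and that $\cF_2$ is generated. Then the general level curve of $f$ on a leaf of $\cF_2$ has a non-rational component, and $k_1+k_2\le5D/6$.
\end{lem}

\begin{proof}
By (P1), $\cF_2$ defines a fibration $\pi:M\to B$ in rational surfaces $N$. The second assertion follows from the first by Lemma \ref{threshold}(2). So suppose that the level curves have rational components.

By (a), $\cK\cap\cF_2$ has rank one and degree at most $0$; let $\zeta$ be a local generator. On the quotient of $M$ by this foliation, $\cF_2$ induces a foliation of rank one and degree at least $k_1+k_2$. By Lemma \ref{threshold}(1), the general level curve is irreducible.

The foliation $\cF_2$ is generically transverse to $V$. Otherwise $dF/F$ would give a non-zero map $\cF_2\to\Oo$. The components of $V\cap N$ are rational curves covering $V$, so $\iota_\zeta\eta=0$. Hence $\iota_\zeta\omega$ is regular along $V$. Contraction with $\omega$ thus gives a regular map $\det\cF_2\to\Omega^1_M$. It vanishes, since $\Omega^1_M$ has no positive summand on test curves. In other words,
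\begin{equation}\label{kills}
\cF_2\subset\ker(\iota_\zeta\omega).
\end{equation}

Take $z$ very general and $\xi,\xi'\in T'$. Let $t,\gamma_0$ and $t',\gamma_0'$ be attached to them as in Lemma \ref{kernel}. The section $t\xi'-t'\xi$ is a multiple of $\zeta$, so $t\gamma_0'=t'\gamma_0$ along $X_z$. Thus the rational section $\gamma_0/t$ of $\Omega^2_{\PP^3}|_{X_z}$ does not depend on $\xi$. Since $X_z\notin\NL_d$, its polar divisor is cut out by a form $g$, and we can write it as $\gamma/g$. Recall that $\ell_1$ divides both $t$ and $\gamma_0$. Hence, on $X_z$,
\[
t/\ell_1=p_\xi\,g,\qquad\gamma_0/\ell_1=p_\xi\,\gamma
\]
for some form $p_\xi$. For $n<d$, restriction to $X_z$ is bijective on sections of $\Oo(n)$ and of $\Omega^2_{\PP^3}(n)$. So these identities hold on $\PP^3$, and so does $t\gamma_0'=t'\gamma_0$. As $\cF_2$ is generated, this means that
\begin{equation}\label{kills2}
\sigma_z^*(\iota_\zeta\omega)=0.
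\end{equation}

Let $\mathcal N$ be the fivefold swept out by the leaves through general points of $\sigma_z(\PP^3)$. The locus of $z'$ with $\pi\sigma_{z'}=\pi\sigma_z$ has tangent space $T'$, so the corresponding sections $\sigma_{z'}$ sweep out $\mathcal N$. By \eqref{kills} and \eqref{kills2}, $\iota_\zeta\omega$ restricts to zero on $\mathcal N$.

The level curves are irreducible, so $\omega|_{\mathcal N}$ is the pull-back by $F$ of a rational form on the total space of $\Oo(d)$. Take residues along the component of $V\cap\mathcal N$ containing $\sigma_z(X_z)$, which dominates $\PP^3$. On this component the holomorphic form $\eta$ is pulled back from $\PP^3$, hence is zero. This contradicts $\alpha\ne0$.
\end{proof}

Let $\cA$ be the graded ring of rational sections of the bundles $\Oo(n)$ on $M$ that are regular near the test curves. It vanishes in negative degrees. By (c), its homogeneous elements factor uniquely, and every rational function on $M$ is a ratio of two of them. Pull-back by a general $\sigma_z$ sends elements of $\cA$ to polynomials, and coprime elements to coprime polynomials.

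A derivation $\partial\ne0$ of negative degree of a graded subring of $\cA$ is locally nilpotent. We recall two standard consequences. Its kernel is closed under taking factors. If $\partial w\ne0=\partial^2w$, then after inverting $\partial w$ the ring is a polynomial ring in $w$ over the kernel.

\begin{lem}\label{first}
If $k_1-k_2\ge2$, then $\cF_1$ is generated by a derivation $\partial_1$ of $\cA$ of degree $-k_1$, and $\partial_1^2f\ne0$; in particular $k_1\le D/2$. In all cases $k_1\le d/2$.
\end{lem}

\begin{proof}
The derivation exists by (b) and (c), and $\partial_1f\ne0$ by (a). If $\partial_1^2f=0$, then $F$ is an affine coordinate on the leaves of $\cF_1$. So $V$ is birational to the space of leaves, contrary to Lemma \ref{rc}. If $k_1-k_2\le1$, then $2k_1-1\le D$.
\end{proof}

\begin{lem}\label{third}
Put $\chi=d-k_1-k_2$. Suppose that $k_j-k_{j+1}\ge2$ for $j=1,2,3$, that $k_1+k_2>D/2$, that $\cF_2$ is generated, and that $k_3>\max(d-2k_1,\,6\chi-d)$. Then $7k_3\le6\chi$.
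\end{lem}

\begin{proof}
Let $\cA^j\subset\cA$ be the subring killed by $\cF_j$, and put $\cA^0=\cA$. A generator of $\cF_j/\cF_{j-1}\simeq\Oo(k_j)$ gives a derivation $\partial_j:\cA^{j-1}\to\cA$ of degree $-k_j$, with kernel $\cA^j$. Bracketing with this generator defines a linear map $\cF_{j-1}\to\Oo$, which must vanish. So $\partial_j$ preserves $\cA^{j-1}$. Elements of degree less than $k_3$ lie in $\cA^3$.

We first put $F$ in Weierstrass form. Set
\[
y=\partial_1F,\quad a=\partial_1y,\quad P=2aF-y^2,\quad u=\partial_2^2P,\quad b=\partial_2u.
\]
Here $a\ne0$ by Lemma \ref{first}, and $\deg a=d-2k_1<k_3$. So $a\in\cA^3$ and $P\in\cA^1$, and $u,b$ are defined. If $b=0$, then $P$ has degree at most $2$ in an affine coordinate for $\partial_2$. The level curves of $F$ on the leaves of $\cF_2$ are then conics, contrary to Lemma \ref{second}. So $b\ne0$.

The element $c=12ab^2$ has degree $6\chi-d<k_3$, so $b,c\in\cA^3$. Direct differentiation shows that $A=6b\,\partial_2P-3u^2$ and $B=6b^2P-u^3-Au$ lie in $\cA^2$. They have degrees $4\chi$ and $6\chi$, and
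\begin{equation}\label{weier}
cF=6(by)^2+u^3+Au+B.
\end{equation}

Suppose $7k_3>6\chi$. Let $w$ be an affine coordinate for $\partial_3$. Over the fraction field of $\cA^3$, the polynomials $A$ and $B$ have degrees at most $4$ and $6$ in $w$. The leaves of $\cF_3$ have coordinates $y,u,w$, and $V$ cuts on them the irreducible surface defined by \eqref{weier}. Such a surface is rational unless its discriminant is non-zero and the equation is non-minimal at a point of the projective $w$-line. By Lemma \ref{rc} there is such a point. It is unique, hence defined over the fraction field of $\cA^3$.

Suppose the point is $w=\infty$. Then $A,B\in\cA^3$. Contracting a generator of $\det\cF_3$ with $dy\wedge du$ gives a non-zero map $\Oo(k_3-\deg ab)\to\cF_3$. Its image kills $y$, $u$ and $\cA^3$, hence $F$. This contradicts (a).

So the point is finite. There is then a prime $l\in\cA$, not in $\cA^3$, with $l^4\mid A$ and $l^6\mid B$. It is coprime to $c$. Pull everything back by a general $\sigma_z$. For forms $s_1,s_2$ of degrees $3\chi-\deg c$ and $2\chi-\deg c$, put
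\[
F_s=c^{-1}\bigl(6(by+cs_1)^2+(u+cs_2)^3+A(u+cs_2)+B\bigr).
\]
This is a polynomial of degree $d$, equal to $F_z$ for $s=0$. So it defines a smooth surface for general $s$.

However, $F_s$ is singular at every common zero of $by+cs_1$, $u+cs_2$ and $l$ at which $c\ne0$. Choose a smooth point of the reduced surface $l=0$ at which $c\ne0$. Since $\deg c<k_3\le\chi$, the $s_i$ have positive degree, and we can prescribe their $1$-jets so that this point is a transverse common zero. Such a zero persists for all nearby $s$, a contradiction.
\end{proof}

\subsection{Counting sections}
\begin{proof}[Proof of Proposition \ref{constant}]
Filter sections by their order of vanishing along a general line. This shows that a torsion-free sheaf on $\PP^n$ with splitting type $(a_i)$ has at most $\sum h^0(\Oo(a_i))$ independent sections. By Proposition \ref{quotient},
\begin{equation}\label{count}
\tau_2-\tau_3\le\sum\binom{k_i+1}2\le\binom d2,\qquad\tau_4\le\sum\binom{k_i}3.
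\end{equation}
Put $\Sigma=\tau_2-\tau_3+\tau_4$ and $\varphi(k)=\binom{k+1}2+\binom k3=(k^3+5k)/6$, so that $\Sigma\le\sum\varphi(k_i)$. If $k_2-k_3\ge2$ and $\cF_2$ is not generated, the elements of $T^\circ\cap T'$ lie in a subsheaf of rank one and degree at most $k_1$. In that case
\begin{equation}\label{count2}
\tau_4\le\sum_{i\ne2}\binom{k_i}3,\qquad\Sigma\le\varphi(k_1)+\sum_{i\ge3}\binom{k_i+2}3.
\end{equation}

\emph{The bound on $\tau_4$.} Suppose $\tau_4>c_0d^3/6$, and put $\kappa_i=k_i/d$. Then
\[
\sum\kappa_i\le1,\qquad\kappa_1\le\tfrac12,\qquad\sum\kappa_i^3>c_0.
\]
Since $\sum\kappa_i^3\le\kappa_1^2$, we have $\kappa_1>0.4$. If $k_2-k_3\le1$, then $2\kappa_2\le1-\kappa_1$, and
\[
\sum\kappa_i^3\le\kappa_1^3+\tfrac14(1-\kappa_1)^3\le\tfrac5{32}<c_0.
\]
So $k_2-k_3\ge2$. Next, $2\kappa_3\le1-\kappa_1$ gives
\[
\sum_{i\ne2}\kappa_i^3\le\kappa_1^3+\kappa_3^2(1-\kappa_1-\kappa_3)\le\kappa_1^3+\tfrac18(1-\kappa_1)^3\le\tfrac9{64}<c_0.
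\]
Hence $\kappa_2>0.28$, and $\cF_2$ is generated by \eqref{count2}. By Lemma \ref{second}, $x=1-\kappa_1-\kappa_2$ lies in $[1/6,\,0.32]$. Therefore
\[
c_0<\sum\kappa_i^3\le\tfrac18+(\tfrac12-x)^3+x^3=\tfrac5{32}+\tfrac32(x-\tfrac14)^2\le\tfrac16,
\]
which forces $x<0.174$. As $6\binom{k_i}3\le(1-4/d)k_i^3$, we also get $c_0<(1-4/d)/6$, that is, $d>392$. The inequalities
\[
\kappa_1^3+(\tfrac56-\kappa_1)^3>c_0-x^3,\qquad\kappa_3^2\,x>c_0-\tfrac18-\tfrac1{27}
\]
now give
\[
\kappa_1>0.49,\quad0.32<\kappa_2<0.35,\quad0.129<\kappa_3<0.174,\quad\kappa_4<0.045.
\]
All the hypotheses of Lemma \ref{third} hold. So $\kappa_1+\kappa_2+\kappa_3\le1-x/7\le41/42$. The partial sums of $(\kappa_i)$ are thus bounded by those of $(\frac12,\frac13,\frac17,\frac1{42},0,\dots)$. By convexity $\sum\kappa_i^3\le c_0$, a contradiction.

\emph{Degrees at most $18$.} If $d\le10$, the bound $k_1\le d/2$ gives $\Sigma\le D(d^2+20)/24\le\binom d2$. Let $11\le d\le18$.

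If $k_1+k_2\le5D/6$, then $k_1\le D/2$ by Lemma \ref{first}. By convexity $\sum k_i^3\le(\frac18+\frac1{27}+\frac1{216})D^3=D^3/6$. Hence $\Sigma\le D(D^2+30)/36\le\binom d2$.

Otherwise $\sum_{i\ge3}k_i<D/6$, so this sum is at most $2$, and $k_2-k_3>D/6-1/2>1$. By Lemma \ref{second}, $\cF_2$ is not generated. Then \eqref{count2} gives $\Sigma\le\varphi(d/2)+4\le\binom d2$.
\end{proof}

\section{Voisin's construction for a weighted K3 surface}\label{sec4}
Voisin \cite{V91} pulls back quartic surfaces by endomorphisms of $\PP^3$. To reach the constant $c_0$ we use instead the K3 surfaces of degree $42$ in $\PP(21,14,6,1)$.

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $d=42n$ and $(a_0,a_1,a_2,a_3)=(21,14,6,1)$. Consider pairs $(G,Q)$, where $G(w_0,\dots,w_3)$ has degree $42$ for these weights and $Q_i\in S_{a_in}$. Let $\mathcal P$ be the open set where $F=G(Q_0,\dots,Q_3)$ is smooth, and let $W$ be the closure of its image in $U_d$.

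The point $G=w_0^2+w_1^3+w_2^7+w_3^{42}$, $Q_i=x_i^{a_in}$ maps to the Fermat surface. At this point, the image $T$ of the differential of $\mathcal P\to U_d$ contains the spaces $x_i^{d-a_in}S_{a_in}$ and all monomials of degree $d$ in the $Q_i$. The first four spaces are in direct sum, so
\begin{equation}\label{dimW}
\dim W\ge\sum\binom{a_in+3}3\ge c_0d^3/6+4.
\end{equation}

We claim that $W\not\subset\NL_d$. Otherwise the Fermat surface has a non-zero real class in $R_{2d-4}$ killed by $T$. Let $\prod x_i^{e_i}$ be a monomial occurring in it, and put $u_i=(e_i+1)/n$, so that $\sum u_i=84$. The monomials span distinct eigenlines for the diagonal automorphisms, and complex conjugation replaces $u_i$ by $42-u_i$. So both our monomial and its conjugate are killed by the monomials of $T$. By duality they are killed by each $x_i^{d-a_in}$, which gives
\[
a_i\le u_i\le42-a_i.
\]
In particular $u_0=21$. After conjugating, we may assume $u_3\le21$.

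Choose the largest integers $p,q$ with $u_1+14p<42$ and $u_2+6q<42$. Then $0\le p\le1$ and $0\le q\le5$. If $(p,q)\ne(1,5)$, then $r=42-14p-6q$ is non-negative, and
\[
u_3+r=105-(u_1+14p)-(u_2+6q)\le105-28-36=41.
\]
If $(p,q)=(1,5)$, take $(p,q,r)=(1,4,4)$ instead. In both cases $Q_1^pQ_2^qQ_3^r\in T$ does not kill our monomial. This proves the claim.

On $\mathcal P$ the $Q_i$ have no common zero and $G$ is quasi-smooth. The primitive cohomology of the surface $G=0$ thus pulls back to a subvariation of $\VV$ with $h^{2,0}=1$, whose $(2,0)$-part is spanned by the Jacobian determinant of $Q$. This variation is not constant, because $Q_1Q_2^4Q_3^4\prod x_i^{a_in-1}\ne0$ in the Jacobian ring of the Fermat surface. By Green's density criterion \cite[Prop.~5.20]{Vbook}, its Hodge loci form a dense set of divisors in $\mathcal P$.

Their images give a Zariski dense set of divisors in $W$, each contained in a component of $\NL_d$. No such component contains $W$, so there are infinitely many of them. By \eqref{dimW}, their codimension is at most $p_g+2d^2-1-c_0d^3/6$.
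\end{proof}

\begin{thebibliography}{99}
\bibitem{Ad} V. Adhihetty, \emph{Special low codimension loci in moduli of degree $d$ surfaces}, arXiv:2612.47257.
\bibitem{An} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).
\bibitem{BT} B. Bakker, J. Tsimerman, \emph{Functional transcendence of periods and the geometric Andr\'e--Grothendieck period conjecture}, Forum Math. Sigma 13 (2025); arXiv:2208.05182.
\bibitem{BKU0} G. Baldi, B. Klingler, E. Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. 235 (2024).
\bibitem{BKU} G. Baldi, B. Klingler, E. Ullmo, \emph{Non-density of the exceptional components of the Noether--Lefschetz locus}, arXiv:2312.11246.
\bibitem{CP15} F. Campana, M. P\u aun, \emph{Orbifold generic semi-positivity: an application to families of canonically polarized manifolds}, Ann. Inst. Fourier 65 (2015).
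\bibitem{CP19} F. Campana, M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).
\bibitem{CDK} E. Cattani, P. Deligne, A. Kaplan, \emph{On the locus of Hodge classes}, J. Amer. Math. Soc. 8 (1995).
\bibitem{Dan} A. Dan, \emph{On a conjecture of Harris}, arXiv:2204.08079.
\bibitem{FFS} O. Fujino, T. Fujisawa, M. Saito, \emph{Some remarks on the semi-positivity theorems}, Publ. RIMS 50 (2014).
\bibitem{Gr} M. Green, \emph{A new proof of the explicit Noether--Lefschetz theorem}, J. Differential Geom. 27 (1988).
\bibitem{Ko94} J. Koll\'ar, \emph{Log surfaces of general type; some remarks}, Contemp. Math. 162 (1994).
\bibitem{Ko96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem{Mo} H. Movasati, \emph{On a counterexample to a conjecture of J. Harris for octic surfaces}, arXiv:2606.26944.
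\bibitem{OSS} C. Okonek, M. Schneider, H. Spindler, \emph{Vector bundles on complex projective spaces}, Birkh\"auser, 1980.
\bibitem{Ot} A. Otwinowska, \emph{Composantes de petite codimension du lieu de Noether--Lefschetz: un argument asymptotique en faveur de la conjecture de Hodge pour les hypersurfaces}, J. Algebraic Geom. 12 (2003).
\bibitem{V89} C. Voisin, \emph{Composantes de petite codimension du lieu de Noether--Lefschetz}, Comment. Math. Helv. 64 (1989).
\bibitem{V90} C. Voisin, \emph{Sur le lieu de Noether--Lefschetz en degr\'es 6 et 7}, Compositio Math. 75 (1990).
\bibitem{V91} C. Voisin, \emph{Contrexemple \`a une conjecture de J. Harris}, C. R. Acad. Sci. Paris S\'er. I 313 (1991).
\bibitem{Vbook} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.
\end{thebibliography}
\end{document}
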